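\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\par\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Flow-Cut Gaps for Directed Multiflows:\\
A Lower Bound of $n^{1/4-o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a directed supply graph and $H$ a directed demand graph.
Suppose that no set of arcs of $G$ separates more demand than its own
capacity. The {\em flow-cut gap} is the factor by which the capacities
must be increased before $H$ has a fractional routing. For graphs on
$n$ nodes the gap is at most $n^{1/3+o(1)}$. The exponent in the lower
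bound $\tilde\Omega(n^{1/7})$ of Chuzhoy and Khanna dates from 2007.
We show that this exponent is not the true one. We prove the following.
\begin{itemize}
\item The directed flow-cut gap is at least $n^{1/4-o(1)}$. This holds
  for acyclic supply graphs, and even if $n$ counts nodes and arcs
  together.
\item The same bound holds for the ratio between the minimum multicut
  and the maximum multiflow, with capacities on arcs or on nodes.
\end{itemize}
The instances are obtained by repeatedly substituting two-terminal
networks for supply arcs, following the primal lower bound of Chekuri,
Shepherd and Weibel for series-parallel graphs. Our networks share
their parts, so that each round of substitution multiplies the gap.
The proofs are elementary and self-contained.
\end{abstract}

\section{Introduction}

Let $G=(V,A)$ be a directed {\em supply graph} with capacities $u_a$ on
its arcs, and let $H$ be a directed {\em demand graph} on $V$ with
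demands $d_f$ on its arcs. We write $d(H)$ for the total demand. A
{\em routing with congestion $\alpha$} sends, for each demand arc
$f=(s,t)$, a total of $d_f$ units of flow along directed $s$-$t$ paths,
and puts at most $\alpha u_a$ units on each arc $a$. A set
$F\subseteq A$ {\em separates} $f$ if $G-F$ has no directed $s$-$t$
path. The pair $G,H$ satisfies the {\em cut condition} if the capacity
of every $F\subseteq A$ is at least the total demand that $F$
separates. Note that $F$ ranges over all sets of arcs, and not only
over those that leave a set of nodes. For such a pair, the
{\em flow-cut gap} is the least congestion of a routing.

A second version of the gap ignores the values $d_f$. A {\em multicut}
is a set of arcs that separates every demand arc. The
{\em multicut gap} is the least capacity of a multicut, divided by the
largest total flow that can be sent between the demand pairs within the
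capacities. These two quantities are the integrality gaps of the
standard linear programs for directed sparsest cut and directed
multicut.

In undirected graphs both gaps are $\Theta(\log n)$ in the worst case
\cite{LR99,GVY,LLR,AR}, and the flow-cut gap has recently been shown to
be bounded for planar graphs and for graphs of bounded treewidth
\cite{OAI}. The directed case is much less well understood. Cheriyan,
Karloff and Rabani \cite{CKR} bounded the multicut gap by
$O(\sqrt{n\log n})$. Gupta \cite{Gupta} improved this to $O(\sqrt n)$,
and Hajiaghayi and R\"acke \cite{HR} obtained the same bound for the
flow-cut gap. Agarwal, Alon and Charikar \cite{AAC} reached
$\tilde O(n^{11/23})$. The current upper bound, $n^{1/3+o(1)}$, is due
to Bodwin and Samborska \cite{BS}.

On the other side, Saks, Samorodnitsky and Zosin \cite{SSZ} showed that
the gap can be linear in the number of demands, on graphs whose size is
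exponential in that number. The first polynomial lower bound in terms
of $n$ was $\tilde\Omega(n^{1/7})$, proved by Chuzhoy and Khanna
\cite{CK}. Bodwin, Hoppenworth and Trabelsi \cite{BHT} recast that
construction in terms of path systems, with the same exponent. To our
knowledge it has remained open whether the exponent $1/7$ can be
raised. We show that it can.

\begin{theorem}\label{thm:main}
For every sufficiently large $n$ there are an acyclic supply graph $G$,
with at most $n$ nodes and arcs in total, and a demand graph $H$, such
that $G,H$ satisfies the cut condition and both its flow-cut gap and
its multicut gap are at least
\[
  n^{1/4}\cdot 2^{-O(\sqrt{\log n\,\log\log n})}.
\]
\end{theorem}

The theorem does not determine the gap. Together with \cite{BS}, it
places the exponent between $1/4$ and $1/3$, and we do not know which
end is closer to the truth.

\medskip
\noindent{\bf Overview of results and techniques:}
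Our plan comes from the lower bound of Chekuri, Shepherd and Weibel
\cite[Section 5]{CSW}, which is a primal version of a construction of
Lee and Raghavendra \cite{LeeR}. There, each supply edge is replaced by
a two-terminal instance whose cuts are large enough to stand in for the
edge. The cut condition is checked one round of replacement at a time,
and the congestion is bounded by comparing the total length of the
demands with the total capacity. In those undirected instances the
bound converges to $2$ as the rounds go on. We follow the same plan,
but we let different two-terminal instances use the same parts.

Our two-terminal networks are called {\em blocks}. A block of level $0$
is one arc of unit capacity. A block of level $m$ has $2c$ {\em slices},
each made of slightly more than $c$ blocks of level $m-1$, and every
slice is divided into $c$ {\em stages}. To cross the block, a path must
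cross one smaller block of each stage, in order, moving to a later
slice each time. It may skip slices. Every slice is used by $c$
different blocks, which divide it into stages in unrelated ways. Making
the slice useless for all of them requires destroying a constant
fraction of it. So each round multiplies the path lengths by $c$, while
the fraction of the network that a multicut must remove drops only by a
constant factor (Section~\ref{sec:cut}).

The danger in sharing is that a path may borrow the arcs of another
block and thereby jump over stages. We prevent this by placing the
blocks in $\Z^4$, with displacements taken from a paraboloid. For each
demand there is then a potential that no move increases, and that every
borrowed move decreases (Section~\ref{sec:long}). After $M$ rounds the
gap is about $c^M$, and everything fits in a box whose four sides are
each about $c^M$. This gives the exponent $1/4$.

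A single round is in essence the construction of Chuzhoy and Khanna
\cite{CK}. Random divisions into stages, and labels that exclude paths
mixing different demands, are their ideas. The use of convexity for
such labels goes back to Behrend \cite{Behrend} and Hesse \cite{Hesse}.
We improve on \cite{CK} in two ways. First, we use many rounds with a
small $c$, and a move at level $m$ reveals only the first $m$ digits of
a demand's direction. Directions that become distinguishable only over
long stretches were used by Bodwin and Hoppenworth \cite{BH} for lower
bounds on shortcut sets. Second, the members of a slice are laid out
parallel to a tangent plane of the paraboloid, where the potential is
almost constant. They therefore need no coordinate of their own.

\section{Basics and Notation}

We record the bound that we use for both gaps, and then fix the
parameters of the construction. We write $[k]=\{0,\dots,k-1\}$.
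Logarithms are to base $2$, and $|\cdot|$ applied to a vector is the
Euclidean norm.

\subsection{Bounding the Gap by Path Lengths}

The following is weak duality with lengths $0$ and $1$, as in the
``standard lower bound'' of \cite{CSW}.

\begin{lemma}\label{lem:standard}
Let $G,H$ satisfy the cut condition, and let $U$ be a set of supply
arcs of capacity $1$. Suppose that every directed path from the tail of
a demand arc to its head uses at least $L$ arcs of $U$. Then the
flow-cut gap and the multicut gap are both at least $L\,d(H)/|U|$.
\end{lemma}
\begin{proof}
A flow of total value $\varphi$ between the demand pairs puts a total
load of at least $L\varphi$ on $U$. Hence a routing of $H$ has
congestion at least $L\,d(H)/|U|$, and a flow within the capacities has
value at most $|U|/L$. By the cut condition, every multicut has
capacity at least $d(H)$.
\end{proof}

\subsection{Parameters and Stages}

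Fix integers $q\ge2$ and $M\ge1$. Let $r$ be the least even integer
with $r\ge6$ and $2^{r^2}\ge4q^4$. Put
\[
 c=q^2,\qquad w=r^2,\qquad Q=qr,\qquad T=2c,\qquad \lambda=20MQ .
\]
Thus $Q^2=cw$, $w\ge36$ and $w=O(\log c)$. The set of {\em digits} is
$\Sigma=[q]^2$, and the set of {\em offsets} is $\Omega=[Q]^2$. Both
are subsets of $\Z^2$, with $|\Sigma|=c$ and $|\Omega|=cw$.

Each digit $i$ divides the offsets into $c$ stages by a map
$\sigma_i:\Omega\to[c]$. A set $B\subseteq\Omega$ {\em covers} $i$ if
$\sigma_i^{-1}(j)\subseteq B$ for some $j\in[c]$. The next lemma is a
routine application of the union bound, and its proof is in
Appendix~\ref{app:stages}.

\begin{lemma}\label{lem:stages}
The maps $\sigma_i$, $i\in\Sigma$, can be chosen so that every
$B\subseteq\Omega$ covers at most $4|B|/w$ digits.
\end{lemma}

We fix such maps for the rest of the paper.

\section{Construction of the Instances}

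We first describe an infinite family of blocks, and then select a
finite part of it.

\subsection{Blocks and Slices}

We write points of $\Z^4$ as $(t,x,y)$ with $t,y\in\Z$ and $x\in\Z^2$,
and call $t$ the {\em time}. A {\em type} of length $m$ is a sequence
$\theta=(\theta_1,\dots,\theta_m)\in\Sigma^m$. Given $\theta$, define
vectors in $\Z^2$ by
\[
 a_0=0,\qquad a_j=Q\,a_{j-1}+\theta_j\quad(1\le j\le m).
\]
The vector $a_j$ lies in $[Q^j]^2$, and it determines
$\theta_1,\dots,\theta_j$, which are its digits in base $Q$. For
$1\le j\le m$ and $h\in\Omega$ put
\begin{equation}\label{eq:vectors}
 v_j=\bigl(T^{j-1},\ \lambda Q^j a_j,\ \lambda|a_j|^2\bigr),\qquad
 f_j(h)=\bigl(0,\ Q^{j-1}h,\ 2\ip{a_{j-1}}{h}\bigr).
\end{equation}
It is important that $v_j$ depends only on $\theta_1,\dots,\theta_j$,
and that $f_j$ depends only on $\theta_1,\dots,\theta_{j-1}$.

For $0\le m\le M$ let $\Lambda_m=T^m\Z\times Q^m\Z^2\times\Z$. A
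{\em block of level $m$} is a pair $K=(\theta,z)$ with a type
$\theta\in\Sigma^m$ and a {\em base} $z\in\Lambda_m$. A block of level
$0$ is just a point of $\Z^4$. For $m\ge1$, the {\em children} of $K$
are the blocks
\[
 K[\tau,h]=\bigl((\theta_1,\dots,\theta_{m-1}),\ z+\tau v_m+f_m(h)\bigr),
 \qquad \tau\in[T],\ h\in\Omega,
\]
of level $m-1$. The {\em stage} of $K[\tau,h]$ in $K$ is
$\sigma_{\theta_m}(h)$.

A {\em slice of level $m$} is given by a type $\eta\in\Sigma^{m-1}$ and
a point $z'\in T^{m-1}\Z\times Q^m\Z^2\times\Z$. It is the family of
blocks $(\eta,z'+f_m(h))$, indexed by $h\in\Omega$. This is well
defined because $f_m$ depends only on $\eta$. For each block $K$ of
level $m$ and each $\tau\in[T]$, the family $(K[\tau,h])_{h\in\Omega}$
is a slice. We call these the $T$ slices of $K$.

\begin{lemma}\label{lem:slices}
Let $1\le m\le M$.
\begin{enumerate}
\item Every block of level $m-1$ belongs to exactly one slice of level
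  $m$, and has exactly one index $h$ in it.
\item For every slice of type $\eta\in\Sigma^{m-1}$ and every digit
  $i$, there is exactly one pair $(K,\tau)$ such that $K$ has type
  $(\eta,i)$ and the slice is $(K[\tau,h])_{h\in\Omega}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(t,x,y)$ be the base of a block of level $m-1$. Its index $h$ must
be $x/Q^{m-1}$ reduced modulo $Q$ in each coordinate. Subtracting
$f_m(h)$ then gives the point $z'$ of the slice. For the second part,
$\tau$ must be the time of $z'$ divided by $T^{m-1}$ and reduced modulo
$T$. The base of $K$ must then be $z'-\tau v_m$. This point lies in
$\Lambda_m$, since the $x$-part of $v_m$ lies in $Q^m\Z^2$.
\end{proof}

The {\em points of} $K=(\theta,z)$ are its descendants of level $0$,
namely
\begin{equation}\label{eq:point}
 p=z+\sum_{j=1}^m\bigl(\tau_jv_j+f_j(h_j)\bigr),
 \qquad \tau_j\in[T],\ h_j\in\Omega .
\end{equation}
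By Lemma~\ref{lem:slices} and induction, for each fixed type $\theta$
every point of $\Z^4$ has exactly one expression of this form. In
particular, the point sets of the blocks of type $\theta$ partition
$\Z^4$. The numbers $\tau_1,\dots,\tau_m$ are the $m$ lowest base-$T$
digits of the time of $p$, whatever the type. The {\em rank} of $p$ in
$K$ is
\[
 \sum_{j=1}^m\sigma_{\theta_j}(h_j)\,c^{j-1}\ \in\ [c^m].
\]

\subsection{The Supply and Demand Graphs}

Each block $K$ has two nodes $\inn(K)$ and $\out(K)$. A point $p$ has
one arc, from $\inn(p)$ to $\out(p)$. We call it a {\em unit arc} and
identify it with $p$. A block $K$ of level $m\ge1$ has the following
arcs, which we call its {\em links}:
\begin{itemize}
\item a {\em descending} link from $\inn(K)$ to $\inn(K[\tau,h])$, for
  each child of stage $0$;
\item an {\em ascending} link from $\out(K[\tau,h])$ to $\out(K)$, for
  each child of stage $c-1$;
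\item a {\em crossing} link from $\out(K[\tau,h])$ to
  $\inn(K[\tilde\tau,\tilde h])$, whenever $\tau<\tilde\tau$ and the
  stage of the second child is one more than that of the first.
\end{itemize}
The {\em network of $K$} consists of the nodes and arcs of $K$ and of
all its descendants. It arises from a network of level $1$ by
substituting a network of level $m-1$ for each unit arc.

Let $R=4T\lambda Q^{2M}$. The {\em top blocks} are the blocks of level
$M$ whose base lies in $\{0\}\times[R]^3$. The supply graph $G$ is the
union of their networks. For each top block $K$, the demand graph $H$
has an arc from $\inn(K)$ to $\out(K)$ with demand $(cw/4)^M$. Unit
arcs have capacity $1$, and links have capacity $d(H)$. Let $U$ be the
set of unit arcs of $G$.

\begin{lemma}\label{lem:size}
We have $d(H)=(c/4)^MR^3$ and $|U|\le 8T^MR^3$. The graph $G$ has at
most $24\,Q^2T^{M+2}R^3$ nodes and arcs in total.
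\end{lemma}
\begin{proof}
There are $c^M$ types of length $M$ and $(R/Q^M)^2R$ admissible bases.
So there are $R^3/w^M$ top blocks, which gives the value of $d(H)$.

By \eqref{eq:vectors}, each of the last three coordinates of
$\tau_jv_j+f_j(h_j)$ lies between $0$ and
$2T\lambda Q^{2j}+4Q^j\le3T\lambda Q^{2j}$. The sum of these bounds
over $j\le M$ is less than $R$. Hence all points of top blocks lie in
the box $[T^M]\times[2R]^3$, which has $N=8T^MR^3$ points.

A block of level $m$ has $(TQ^2)^m$ points, and blocks of the same type
are disjoint. So $G$ contains at most $c^mN/(TQ^2)^m=N/(2Q^2)^m$ blocks
of level $m$. It follows that $G$ has at most $3N$ nodes, at most $N$
unit arcs, and at most $N/Q^2$ blocks of positive level. Each of these
blocks has at most $2(TQ^2)^2$ links. The total is at most
$4N+2T^2Q^2N\le3T^2Q^2N$.
\end{proof}

We next describe how a path passes from one unit arc to the next. A
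{\em step of $K$} is a pair $(p,\tilde p)$ of points such that
$p$ lies in a child $K[\tau,h]$, the point $\tilde p$ lies in a child
$K[\tilde\tau,\tilde h]$ with $\tilde\tau>\tau$, and the rank of
$\tilde p$ in $K$ is one more than that of $p$.

\begin{lemma}\label{lem:steps}
Any two consecutive unit arcs on a directed walk in $G$ form a step of
some block. If $K$ is a top block, then on every directed path from
$\inn(K)$ to $\out(K)$ the first unit arc is a point of rank $0$ in
$K$, and the last is a point of rank $c^M-1$ in $K$. Moreover, $G$ is
acyclic.
\end{lemma}
\begin{proof}
The only links that leave an in-node are descending, and the only links
that enter an out-node are ascending. If descending links lead from
$\inn(K')$ to $\inn(p)$, then $p$ is a point of rank $0$ in $K'$. If
ascending links lead from $\out(p)$ to $\out(K')$, then $p$ is a point
of the largest possible rank in $K'$. Since only unit arcs go from
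in-nodes to out-nodes, this proves the second statement.

Between consecutive unit arcs $p$ and $\tilde p$, a walk uses some
ascending links, then one crossing link, and then some descending
links. Suppose that the crossing link belongs to a block $K'$ of level
$m$, and joins a child of stage $j$ to a child of stage $j+1$. The
ranks of $p$ and $\tilde p$ in $K'$ are then $jc^{m-1}+(c^{m-1}-1)$ and
$(j+1)c^{m-1}$. So $(p,\tilde p)$ is a step of $K'$.

Links alone form no cycle, because descending links lower the level,
ascending links raise it, and no link goes from an in-node to an
out-node. Every step increases the time, so no cycle contains a unit
arc either.
\end{proof}

\section{The Instances Satisfy the Cut Condition}\label{sec:cut}

Let $F$ be a finite set of unit arcs. A block $K$ is {\em severed} if
its network, with $F$ removed, has no directed path from $\inn(K)$ to
$\out(K)$. Let $b_m$ be the number of severed blocks of level $m$,
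counted over all types and all bases. Thus $b_0=|F|$. We control these
numbers one round of substitution at a time.

\begin{lemma}\label{lem:round}
For $1\le m\le M$ we have $b_m\le \dfrac{4}{cw}\,b_{m-1}$.
\end{lemma}
\begin{proof}
For a slice $S$ of level $m$, let $B_S\subseteq\Omega$ be the set of
indices of its severed members. Call a pair $(S,i)$ {\em bad} if $B_S$
covers the digit $i$. The first part of Lemma~\ref{lem:slices} gives
$\sum_S|B_S|=b_{m-1}$. By Lemma~\ref{lem:stages}, there are at most
$4b_{m-1}/w$ bad pairs.

Consider a block $K$ of level $m$ whose type ends in the digit $i$.
Suppose that $K$ has $c$ slices $S$ for which $(S,i)$ is not bad, say
those numbered $\tau^0<\dots<\tau^{c-1}$. For each $j\in[c]$, the slice
numbered $\tau^j$ contains a child of stage $j$ that is not severed.
Take a path avoiding $F$ through each of these children. The links of
$K$ join these paths into a walk from $\inn(K)$ to $\out(K)$, so $K$ is
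not severed.

Hence a severed block gives rise to at least $T-(c-1)>c$ bad pairs. By
the second part of Lemma~\ref{lem:slices}, no pair arises from two
different blocks. Therefore $c\,b_m\le4b_{m-1}/w$.
\end{proof}

\begin{corollary}\label{cor:cut}
The pair $G,H$ satisfies the cut condition.
\end{corollary}
\begin{proof}
A set of arcs that contains a link has capacity at least $d(H)$. So let
$F\subseteq U$. The network of each top block is a subgraph of $G$.
Thus if $F$ separates the demand of a top block, then that block is
severed. By Lemma~\ref{lem:round}, the total demand separated is at
most $(cw/4)^Mb_M\le b_0=|F|$.
\end{proof}

\section{Paths Between Demand Pairs are Long}\label{sec:long}

In this section we fix a type $\theta\in\Sigma^M$, and let $a_j,v_j,f_j$
be its vectors. Put $\xi=a_M/Q^M\in\mathbb{R}^2$ and consider the
linear function
\[
 \psi(t,x,y)=2\ip{\xi}{x}-y .
\]
Every point $p$ lies in exactly one block $(\theta,z)$ of level $M$.
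We define the {\em potential} of $p$ to be $\Phi(p)=\psi(z)$. Our aim
is to show that a step of a block whose type is not a prefix of
$\theta$ lowers the potential.

We begin with two technical lemmas. For $0\le j\le M$ let
$e_j=Q^j\xi-a_j=\sum_{i>j}Q^{j-i}\theta_i$. Each coordinate of $e_j$
lies between $0$ and $(q-1)/(Q-1)\le1/r$. Since $r\ge6$,
\begin{equation}\label{eq:e}
 |e_j|\le 1/4 .
\end{equation}

\begin{lemma}\label{lem:compare}
Let $\theta'$ be a type of length $m\le M$, with vectors
$a'_j,v'_j,f'_j$, and put $\delta_j=a_j-a'_j$. For $1\le j\le m$ and
$h\in\Omega$ the following hold.
\begin{enumerate}
\item $\frac{\lambda}{2}|\delta_j|^2\le\psi(v_j)-\psi(v'_j)
       \le\frac{3\lambda}{2}|\delta_j|^2$.
\item $\psi(f'_j(h))=2\ip{\delta_{j-1}+e_{j-1}}{h}$.
\item $|\delta_j|\ge\frac{3Q}{4}|\delta_{j-1}|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Note that $Q^j\xi-a'_j=\delta_j+e_j$. By \eqref{eq:vectors},
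\[
 \psi(v'_j)=\lambda\bigl(2\ip{Q^j\xi}{a'_j}-|a'_j|^2\bigr)
 =\lambda\bigl(|Q^j\xi|^2-|\delta_j+e_j|^2\bigr).
\]
The same formula with $\delta_j=0$ gives $\psi(v_j)$. The difference is
$\lambda(|\delta_j|^2+2\ip{\delta_j}{e_j})$. As $\delta_j$ is an
integer vector, \eqref{eq:e} gives
$|2\ip{\delta_j}{e_j}|\le|\delta_j|/2\le|\delta_j|^2/2$. This proves
the first statement. The second follows from
$\psi(f'_j(h))=2\ip{Q^{j-1}\xi-a'_{j-1}}{h}$.

For the third we may assume that $\delta_{j-1}\ne0$, so that
$|\delta_{j-1}|\ge1$. We have
$\delta_j=Q\delta_{j-1}+(\theta_j-\theta'_j)$, and
$|\theta_j-\theta'_j|\le\sqrt2\,q\le Q/4$. The claim follows from the
triangle inequality.
\end{proof}

Let $\tau_1(p),\dots,\tau_M(p)$ be the $M$ lowest base-$T$ digits of
the time of $p$, and put
\[
 \Phi_0(p)=\psi(p)-\sum_{j=1}^M\tau_j(p)\,\psi(v_j).
\]

\begin{lemma}\label{lem:approx}
For every point $p$ we have $|\Phi(p)-\Phi_0(p)|\le MQ$.
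\end{lemma}
\begin{proof}
Write $p$ as in \eqref{eq:point} for the type $\theta$. Then
$\Phi_0(p)-\Phi(p)=\sum_{j=1}^M\psi(f_j(h_j))$. By the second part of
Lemma~\ref{lem:compare} with $\theta'=\theta$, the $j$th term is
$2\ip{e_{j-1}}{h_j}$. Its absolute value is at most
$2\cdot\frac14\cdot\sqrt2\,Q\le Q$.
\end{proof}

We can now prove the main lemma of this section.

\begin{lemma}\label{lem:potential}
Let $(p,\tilde p)$ be a step of a block $K'$ of level $m$ and type
$\theta'$.
\begin{enumerate}
\item If $\theta'=(\theta_1,\dots,\theta_m)$, then $p$ and $\tilde p$
  lie in the same block of type $\theta$, and the rank of $\tilde p$ in
  that block is one more than the rank of $p$. In particular
  $\Phi(\tilde p)=\Phi(p)$.
\item Otherwise $\Phi(\tilde p)<\Phi(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case, Lemma~\ref{lem:slices} shows that $K'$ is a block of
type $\theta$ or a descendant of one. The rank of a point of $K'$ in
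that block is its rank in $K'$ plus a number that depends only on $K'$.
This proves the first statement.

In the second case we use the notation of Lemma~\ref{lem:compare}.
Since $a'_m$ determines $\theta'$, we have $\delta_m\ne0$, and so
$|\delta_m|\ge1$. Let $(\tau_j,h_j)_{j\le m}$ and
$(\tilde\tau_j,\tilde h_j)_{j\le m}$ be the coordinates
\eqref{eq:point} of $p$ and $\tilde p$ in $K'$. The numbers $\tau_j$
and $\tilde\tau_j$ are the $m$ lowest digits of the two times, and the
higher digits of these times agree. Hence
\begin{equation}\label{eq:change}
 \Phi_0(\tilde p)-\Phi_0(p)=
 -\sum_{j=1}^m(\tilde\tau_j-\tau_j)\bigl(\psi(v_j)-\psi(v'_j)\bigr)
 +\sum_{j=1}^m2\ip{\delta_{j-1}+e_{j-1}}{\tilde h_j-h_j}.
\end{equation}
We bound the two terms separately.

The third part of Lemma~\ref{lem:compare}, together with $Q\ge12$,
gives
\[
 \sum_{j<m}|\delta_j|^2
 \le|\delta_m|^2\sum_{i\ge1}\Bigl(\frac{16}{9Q^2}\Bigr)^i
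 \le\frac{2}{Q^2}\,|\delta_m|^2 .
\]
By the definition of a step, $\tilde\tau_m-\tau_m\ge1$. For $j<m$ we
have $\tilde\tau_j-\tau_j\ge-T$. By the first part of
Lemma~\ref{lem:compare}, the first term of \eqref{eq:change} is
therefore at most
\[
 -\frac{\lambda}{2}|\delta_m|^2
 +\frac{3\lambda T}{2}\cdot\frac{2}{Q^2}|\delta_m|^2
 =-\lambda\Bigl(\frac12-\frac6w\Bigr)|\delta_m|^2
 \le-\frac{\lambda}{3}|\delta_m|^2 .
\]

In the second term,
$|\delta_{j-1}+e_{j-1}|\le|\delta_m|+\frac14\le\frac54|\delta_m|^2$ and
$|\tilde h_j-h_j|\le\sqrt2\,Q$. So each summand is at most
$4Q|\delta_m|^2$, and the whole term is at most $4MQ|\delta_m|^2$.

By Lemma~\ref{lem:approx}, passing from $\Phi_0$ to $\Phi$ changes the
difference by at most $2MQ$. Since $\lambda=20MQ$, we conclude that
\[
 \Phi(\tilde p)-\Phi(p)
 \le\Bigl(-\frac{\lambda}{3}+6MQ\Bigr)|\delta_m|^2<0 .
\]
\end{proof}

\begin{corollary}\label{cor:long}
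For every top block $K$, every directed path in $G$ from $\inn(K)$ to
$\out(K)$ uses exactly $c^M$ unit arcs.
\end{corollary}
\begin{proof}
Let $\Phi$ be the potential defined by the type of $K$, and let
$p_1,\dots,p_L$ be the unit arcs of the path in order. By
Lemma~\ref{lem:steps}, both $p_1$ and $p_L$ are points of $K$, so
$\Phi(p_1)=\Phi(p_L)$. By the same lemma each pair $(p_i,p_{i+1})$ is a
step. No step raises the potential, so none of these steps lowers it.
Hence each of them falls under the first case of
Lemma~\ref{lem:potential}. It follows that all the $p_i$ are points of
$K$, and that their ranks increase by one at a time. The first rank is
$0$ and the last is $c^M-1$, so $L=c^M$.
\end{proof}

\section{Lower Bound on the Flow-Cut Gap in Directed Graphs}

Combining the last two sections, we obtain a bound for each choice of
the parameters.

\begin{theorem}\label{thm:param}
For all $q\ge2$ and $M\ge1$, the supply graph $G$ is acyclic, the pair
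$G,H$ satisfies the cut condition, and its flow-cut gap and multicut
gap are both at least $\frac18(c/8)^M$. The number of nodes and arcs of
$G$ is at most
\[
 n(q,M):=24\,Q^2T^{M+2}R^3=(2c^4w^3)^M\cdot M^3\cdot c^{O(1)} .
\]
\end{theorem}
\begin{proof}
The graph is acyclic by Lemma~\ref{lem:steps}, and the cut condition is
Corollary~\ref{cor:cut}. By Corollary~\ref{cor:long} we may apply
Lemma~\ref{lem:standard} with $L=c^M$. With the counts of
Lemma~\ref{lem:size}, both gaps are at least
\[
 \frac{c^M\cdot(c/4)^MR^3}{8\,(2c)^MR^3}=\frac18\Bigl(\frac c8\Bigr)^M .
\]
The bound on the size is Lemma~\ref{lem:size}, where
$R=160\,cMQ\,(cw)^M$.
\end{proof}

We are now ready to choose the parameters.

\medskip
\noindent{\bf Proof of Theorem~\ref{thm:main}:}
Put $\ell=\sqrt{\log n\,\log\log n}$ and $q=2^{\lceil\ell\rceil}$. Then
$c=2^{\Theta(\ell)}$ and $\log w=O(\log\log n)$. For large $n$ we have
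$n(q,1)=2^{O(\ell)}\le n$. Let $M$ be the largest integer with
$n(q,M)\le n$. Since $c^{4M}\le n$, we have $M=O(\log n/\ell)$, and
hence $(M+1)\log(2w^3)=O(\ell)$. Therefore
\[
 n<n(q,M+1)\le c^{4M}\,2^{O(\ell)} .
\]
Also $8^{M+1}=2^{O(\ell)}$. By Theorem~\ref{thm:param}, both gaps are
at least $c^M/8^{M+1}\ge n^{1/4}2^{-O(\ell)}$.
\hfill$\Box$

\medskip
\noindent{\bf Remark:} The theorem also holds when capacities and cuts
are on nodes instead of arcs. Subdivide each unit arc by a node of
capacity $1$, and give every other node capacity $d(H)$. The proofs of
Lemma~\ref{lem:standard} and Corollary~\ref{cor:cut} apply with the new
nodes in place of the unit arcs, and the size at most triples.

\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:stages}}\label{app:stages}

For each digit $i$, independently, choose $\sigma_i$ uniformly among
the maps whose $c$ stages all have size $w$. A given stage lies inside
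a given set of $b$ offsets with probability
$\binom bw/\binom{cw}{w}\le(b/cw)^w$.

Suppose that some set $B$ covers $k>4|B|/w$ digits. Then $1\le k\le c$.
Since $r$ is even, $b=kw/4$ is an integer, and $|B|<b\le cw/4$. So
there are $k$ digits, a stage of each, and a set of exactly $b$ offsets
that contains all of these stages. For a given $k$, the probability of
this event is at most
\[
 c^{2k}\binom{cw}{b}\Bigl(\frac{b}{cw}\Bigr)^{4b}
 \le c^{2k}\Bigl(e\Bigl(\frac{b}{cw}\Bigr)^{3}\Bigr)^{b}
 \le c^{2k}\,16^{-b}
 =\bigl(c^2\,2^{-w}\bigr)^k\le4^{-k}.
\]
Here we used $e/64<1/16$ and $2^w\ge4c^2$. The sum over $k\ge1$ is less
than $1$, so some choice of the maps has the required property.
\hfill$\Box$

\end{document}
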